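\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\ic}{\mathcal{I}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Noether-Lefschetz theory and asymptotic irreducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the smooth surfaces of degree $d\geq 5$ in $\Ps^3$ whose N\'eron-Severi group contains a given primitive lattice of rank two, spanned by the hyperplane class and one more class. We prove that, as the discriminant tends to infinity, a single irreducible component carries almost all the volume of the general components of this locus, over every compact region of the space of smooth surfaces. The proof rests on the ergodicity of the foliation by Hodge loci of real classes.

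\bigskip\noindent {\it Keywords}: Noether-Lefschetz Theory, N\'eron-Severi group, Monodromy, Ergodic foliations.

\medskip\noindent {\it MSC2020}\,: 14C22, 14C30, 14D05, 14D07, 14J70, 37A17.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Noether and Lefschetz, the N\'eron-Severi group of a very general complex surface $X\subset\Ps^3$ of degree $d\geq 4$ is generated by the hyperplane class $h$. In the space $B\subset|\oc_{\Ps^3}(d)|$ of smooth surfaces the exceptions form the Noether-Lefschetz locus. It has countably many components, of codimension between $d-3$ and $p:=\binom{d-1}{3}$ (\cite{Green}, \cite{V1}), and those of codimension $p$ are called \emph{general}. The general components are dense, by Ciliberto, Harris, Miranda and Green \cite{CHM}. The others may be infinite in number \cite{V2}, but they are not Zariski dense, by Baldi, Klingler and Ullmo \cite{BKU}.

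Lopez \cite{Lopez} computed the N\'eron-Severi group of a very general surface of large degree through a given curve, and Di Gennaro and Franco \cite{DGF} extended his result to higher dimension by a study of the integral monodromy. These theorems pass from a family of surfaces to its lattice. We are concerned with the converse problem, that of classifying the components: \emph{to what extent does the lattice determine the family?}

To make the question precise, let $L\in H^2(X;\bZ)$ be a class whose image $\lambda$ in $H^2(X;\bZ)/\bZ h$ is primitive. The \emph{type} of $\lambda$ is the pair $\tau=(N,k)$, where
$$
N=(L\cdot h)^2-d\,L^2,\qquad k=L\cdot h \bmod d .
$$
It determines the lattice $\bZ h\oplus\bZ L$. Since $L^2\equiv L\cdot K_X \bmod 2$ one has $N\equiv k^2+d^2k \bmod 2d$, and $N>0$ when $L$ is algebraic. From now on a type is any pair with these two properties. Denote by $NL(\tau)$ the variety of pairs $(X,\lambda)$, with $X\in B$ and $\lambda$ algebraic of type $\tau$. It is finite and unramified over $B$. Let $NL^{\gen}(\tau)$ be the union of its general components, i.e. those of dimension $m:=\dim B-p$, with the reduced structure.

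When $d=4$ the Torelli theorem and the surjectivity of the period map reduce the question to lattice theory, and $NL(\tau)$ is irreducible or empty. When $d\geq 5$ the image of the period map has positive codimension, and this method breaks down. Tayou and Tholozan \cite{TT} proved that $NL^{\gen}(\tau)$ equidistributes in $B$ as $N\to\infty$. Locally, however, this locus consists of a growing number of sheets, and equidistribution does not say which sheets belong to the same component. We show that almost all of them do.

Let $\omega$ be the Fubini-Study form on $B$. For a variety $Z$ of pure dimension $m$ over $B$ and a function $\varphi$ on $B$, put $\vol_\varphi(Z):=\int_Z\varphi\,\omega^m$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $d\geq 5$. For every type $\tau=(N,k)$ with $N$ large enough there is an irreducible component $\cC(\tau)$ of $NL^{\gen}(\tau)$ such that
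$$
\lim_{N\to\infty}\ \frac{\vol_\varphi(\cC(\tau))}{\vol_\varphi(NL^{\gen}(\tau))}=1
$$
for every nonzero continuous function $\varphi\geq 0$ with compact support in $B$.
\end{theorem}

\noindent This property determines $\cC(\tau)$ for all but finitely many types. So the lattices of large discriminant index a distinguished sequence of components, which asymptotically account for all the general ones. In particular the density theorem of \cite{CHM} holds for one component at a time:

\begin{theorem}\label{thm2}
Let $d\geq5$, and put $b:=d^3-4d^2+6d-3$. For $N$ large, the image of $\cC(\tau)$ in $B$ is a general component of the Noether-Lefschetz locus, and its very general member has N\'eron-Severi group $\bZ h\oplus\bZ L$. Its degree is at least $cN^{b/2-1}$, where $c>0$ depends only on $d$. Every nonempty Euclidean open subset of $B$ meets it for all but finitely many $\tau$.
\end{theorem}

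\noindent Theorem \ref{thm1} is an asymptotic statement. It does not exclude further general components of small volume, and it gives no control of volumes near the discriminant.

The proof has two parts. First we take the surfaces through a suitable curve, as in \cite{Lopez} and \cite{DGF}. Their integral monodromy group is arithmetic, and with the help of Kazhdan's property (T) we deduce that most sheets of $NL(\tau)$ close to this family lie on one component. Then we spread this conclusion to the whole of $B$ along the Hodge loci of \emph{real} classes. These loci form a foliation, already implicit in Green's density argument, and we prove that it is ergodic (Theorem \ref{thma}).

The ergodicity may be of interest in itself. Its analogue for abelian differentials on curves of arbitrary genus is due to Calsamiglia, Deroin and Francaviglia \cite{CDF} and to Hamenst\"adt \cite{Ham}. Our method is different: we show that an invariant set has zero perimeter. It draws on the subharmonicity of the Hodge norm, as used by Forni \cite{Forni}; on the principle that expansion of covectors forces regularity of invariant functions (compare \cite{DD}); and on the criterion for constancy discussed in \cite{Brezis}.

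\section{Preliminaries}

\begin{notations}\label{not1}
(i) In this section $B'$ is a connected finite \'etale cover of $B$. For $x\in B'$ let $V_x$ be the real primitive cohomology of the surface $X_x$. It has dimension $b$, and the intersection form $q$ has signature $(2p,b-2p)$. The Zariski closure of the monodromy group contains $SO(V_x)$ \cite{Beau}. Denote by $\cH^{2,0},\cH^{1,1},\cH^{0,2}$ the primitive Hodge bundles, by $|\cdot|$ the Hodge norm, and by $\theta_v:\cH^{i,j}_x\to\cH^{i-1,j+1}_x$ the derivative of the period map along $v\in T_xB'$. For a real class $\eta$ one has
\begin{equation}\label{norm}
|\eta|^2=2|\eta^{0,2}|^2+|\eta^{1,1}|^2=4|\eta^{0,2}|^2-q(\eta).
\end{equation}

(ii) For $\xi=(x,\lambda)$ with $\lambda\in\cH^{1,1}_x$, put $K_\xi:=\{v\in T_xB':\theta_v\lambda=0\}$. We say that $\xi$ is \emph{regular} if $K_\xi$ has codimension $p$. We say that $\xi$ is \emph{nondegenerate} if moreover the only elements of $\cH^{2,0}_x\oplus\cH^{1,1}_x$ killed by all $\theta_v$, $v\in K_\xi$, are the multiples of $\lambda$. Both conditions are Zariski open.

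(iii) Let $\cE$ be the manifold of pairs $(x,\lambda)$ with $\lambda\neq0$ real of type $(1,1)$, and let $\cS\subset\cE$ be the sphere bundle $q(\lambda)=-1$. In a local flat trivialization define $D:\cE\to V$ by $D(x,\lambda)=\lambda$. If we split $T\cE$ by the Chern connection of $\cH^{1,1}$, then
\begin{equation}\label{dD}
dD(v,w)=w+\theta_v\lambda+\overline{\theta_v\lambda}.
\end{equation}
Hence $D$ is a submersion exactly on the set $\cE^{\reg}$ of regular points. Its fibres define a foliation of $\cE^{\reg}$, and of $\cS^{\reg}$. The leaf through $\xi$ is locally the Hodge locus of $\lambda$, a complex manifold of dimension $m$ with tangent space $K_\xi$.
\end{notations}

\begin{lemma}\label{nondeg}
The degenerate points of $\cS$ form a closed real analytic subset of codimension at least $2$. In particular its complement is connected.
\end{lemma}

\begin{proof}
Let $Z\subseteq\cH^{1,1}$ be the algebraic set of degenerate complex classes. First we check that $Z\neq\cH^{1,1}$. Put $S=\bC[t_0,\dots,t_3]$, and let $A=S/(t_0^{d-1},\dots,t_3^{d-1})$ be the Jacobian ring of the Fermat surface. The Hodge spaces are $A_{d-4},A_{2d-4},A_{3d-4}$, and $\theta$ is multiplication by $S_d$, up to constants (\cite{Voisin}, Chapter 6). Take $\lambda=(t_0+\dots+t_3)^{2d-4}$, and let $I\subset S$ be its annihilator. By the strong Lefschetz property \cite{Stanley}, multiplication by $\lambda$ is injective on $A_j$ for $j\leq d-2$, and maps $A_j$ onto $A_{j+2d-4}$ for $j\geq d-2$. So $\lambda$ is regular, $K_\xi$ is the image of $I_d$, and $S/I$ is Gorenstein of socle degree $2d-4$ with $I_{d-2}=0$.

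In the minimal resolution of $S/I$ the third module is generated in degrees $\geq d+1$, and it is dual to the first one with a shift by $2d$. Therefore $I$ is generated in degree $d-1$. If $\eta\in A_{2d-4}$ is killed by $I_d$, it is then orthogonal to $I_{2d-4}$, so $\eta\in\bC\lambda$. If $\eta\in A_{d-4}$ is killed by $I_d$, it is orthogonal to $I_{3d-4}=S_{3d-4}$, so $\eta=0$. Thus $\lambda$ is nondegenerate.

Now suppose that $Z\cap\cE$ contains a real hypersurface. The $x$ with $\cE_x\subseteq Z_x$ lie in a proper algebraic subset of $B'$, which has real codimension $\geq2$. So $Z_x\cap\cE_x$ has codimension one in $\cE_x$ for all $x$ in a Euclidean open set. For these $x$, the cone $Z_x$ and its conjugate share a hypersurface component different from the quadric $q=0$.

Let $\cH$ be the algebraic flat bundle with fibres $V_x\otimes\bC$. Consider the variety of triples $(x,\bar y,g)$, where $\bar y$ lies in the conjugate variety $\overline{B'}$ and $g:\cH_x\to\overline{\cH}_{\bar y}$ is an isometry. When $g$ makes the two Hodge filtrations opposite it identifies their middle graded pieces, so that we may compare $Z_x$ with $\overline{Z}_{\bar y}$. Let $Y$ be the constructible set of triples for which these cones share a hypersurface component other than the quadric. The real structure defines a flat local section $g(x,\bar y)$, which lies in $Y$ along an open piece of the diagonal $y=x$. By the identity principle the whole section, with all its analytic continuations, lies in the Zariski closure of $Y$. Since the monodromy is Zariski dense in a group containing $SO(V_x)$, the set $Y$ is dense in a component of the variety of triples. Hence, for general $x$ and $y$, the general translate of some component of $Z_x$ under $SO(\cH^{1,1}_x)$ is one of finitely many hypersurfaces. This component is then invariant. But the quadric is the only invariant hypersurface which is a cone, a contradiction.
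\end{proof}

\begin{notations}\label{not2}
(i) Give $B'$ a K\"ahler metric of Poincar\'e type along a normal crossing boundary. It is complete and has finite volume. Moreover every point is the centre of a locally biholomorphic map from a fixed ball, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives \cite{Kob}. All local estimates below are made in these charts. By the Schwarz lemma for period maps \cite{GS} and the Cauchy estimates, $\theta$ and its covariant derivatives are bounded on $B'$.

Give $\cE$ the metric defined by this metric, the Hodge norm and the splitting in (\ref{dD}). We only work in the region $1/5<|\lambda|<5$, which has finite volume. The symbols $\ll$ and $O$ imply constants which are uniform in this region.

(ii) Let $J(\xi)$ be the $p$-th exterior power of the map $v\mapsto\theta_v\lambda$. It is a section of a Hermitian bundle on $\cE$, bounded together with its derivatives, and $\cE^{\reg}=\{J\neq0\}$. Put
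$$
G:=(|\nabla J|^2+|J|)^{1/2},\qquad \ell:=|J|/G,\qquad \rho:=|J|^2/G,\qquad d\nu:=|J|^2\,d\vol .
$$
By (\ref{dD}) and the coarea formula, $\nu$ is, up to a constant, the product of the volume on the leaves with the Lebesgue measure on $V$. The functions $\ell$ and $\rho$ will measure the size of a foliation chart, along the leaves and in $V$ respectively.

(iii) For $\xi=(x,\lambda)\in\cE^{\reg}$ and $\mu\in V_x$, lift the segment from $\lambda$ to $\lambda+\mu$ to a path in $\cE^{\reg}$ which starts at $\xi$ and is orthogonal to the leaves. When the lift exists we denote its endpoint by $\xi\oplus\mu$.

(iv) A function $F\geq0$ on $(0,1)$ is \emph{negligible} if $\int_\eps^1F(r)\,dr/r=o(\log(1/\eps))$ as $\eps\to0$. In this case $\liminf_{r\to0}F(r)=0$. Bounded functions tending to $0$ at $0$ are negligible. If $F$ is negligible then so is $F^\sharp(r):=r^{-1}\int_0^rF(s)\,ds$, because by Fubini's theorem
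$$
\int_\eps^1F^\sharp\,\frac{dr}{r}\leq\int_\eps^1F\,\frac{ds}{s}+\sum_{j\geq0}2^{-j}\int_{2^{-j-1}\eps}^{1}F\,\frac{ds}{s}.
$$

(v) Since $\cS$ is complete of finite volume, Lemma \ref{nondeg} provides smooth functions $0\leq\zeta\leq1$ on $\cS$, equal to $1$ outside a compact subset of $\cS^{\reg}$, with $\int(\zeta+|\nabla\zeta|)\,d\vol$ arbitrarily small. We extend them to $\cE$ as constants on the rays.
\end{notations}

\begin{lemma}\label{est}
There is $c_0>0$ for which the following properties hold.

(a) On the ball of radius $c_0\ell(\xi)$ about $\xi\in\cE^{\reg}$, the functions $|J|$, $\ell$, $\rho$ vary by bounded factors. The derivatives of $\log\rho$ and of $K_\xi$ are $O(1/\ell)$.

(b) For $|\mu|\leq c_0\rho(\xi)$ the point $\xi\oplus\mu$ is defined, at distance $O(|\mu|/|J|)$ from $\xi$. For flat $\mu$, the local map $\xi\mapsto\xi\oplus\mu$ sends leaves to leaves and multiplies $\nu$ by $1+O(|\mu|/\rho)$. If $|\mu|,|\mu'|\leq c_0\rho(\xi)$, then $(\xi\oplus\mu)\oplus\mu'$ and $\xi\oplus(\mu+\mu')$ are defined and lie on the same leaf.

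(c) Over the region $1/4\leq|\lambda|\leq4$, the functions $1$, $\ell^{-1}$, $\rho^{-1}$ are $\nu$-integrable, and
$$
F_0(r):=r^{-1}\int\ell^{-1}\min(1,r^2/\rho^2)\,d\nu
$$
is negligible.
\end{lemma}

\begin{proof}
(a) We have $|\nabla G|\ll1$, $|\nabla J|\leq G$ and $\ell\leq G\ll1$. So $G$ and $|J|$ vary by bounded factors on the ball, and their logarithmic derivatives are $O(1/\ell)$. The space $K_\xi$ is determined by the line spanned by the decomposable tensor $J$, hence its covariant derivative is $O(|\nabla J|/|J|)$.

(b) Since $\theta$ is bounded, the smallest singular value of $v\mapsto\theta_v\lambda$ is $\gg|J|$. So the orthogonal lift of the constant vector field $\mu$ has length $O(|\mu|/|J|)$. After decreasing $c_0$, the lifted paths remain in the ball of (a), because $\rho=|J|\ell$. The flow of the lift covers a translation of $V$. It changes the volume of the leaves at a rate given by their mean curvature, which is $O(1/\ell)$ by (a). Finally, $s\mapsto(\xi\oplus s\mu)\oplus((1-s)\mu+\mu')$ is a path in a fibre of $D$.

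(c) The three integrals are those of the bounded functions $|J|^2$, $G|J|$, $G$ with respect to $d\vol$. Put $f:=(|J|^2+\eps^2)^{1/2}$. Integrating first in $r$, and then separating the cases $|J|\geq\eps$ and $|J|<\eps$, we get
$$
\int_\eps^1F_0\,\frac{dr}{r}\ll\int\frac{G|J|}{\max(\rho,\eps)}\,d\vol\ll1+\int\frac{|\nabla J|^2}{f}\,d\vol .
$$
Let $\Delta$ be the Laplacian of $\cE$. We have $|\nabla f|\ll1$ and $f\Delta f+|\nabla f|^2=|\nabla J|^2+O(|J|)$. Since $|\nabla f|\leq|\nabla J|$, there is a constant $C$ with
$$
\Delta f\geq-C,\qquad |\nabla J|^2/f\leq\Delta f+|\nabla f|^2/f+C .
$$
Take $\zeta$ as in Notations \ref{not2}, (v), multiplied by a fixed cutoff in $|\lambda|$ which equals $1$ on our region, and put $\delta:=\int(\zeta+|\nabla\zeta|)\,d\vol$. Integration by parts gives $\int\zeta(\Delta f+C)\ll\delta$. Choose $C'$ so that $l:=\log(C'/f)\geq0$; then $l\ll\log(1/\eps)$. Since $\operatorname{div}(l\nabla f)=l\Delta f-|\nabla f|^2/f$, we obtain
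$$
\int\zeta\,\frac{|\nabla f|^2}{f}\leq\int\zeta\,l\,(\Delta f+C)+\int l\,|\nabla\zeta||\nabla f|\ll\delta\log(1/\eps).
$$
Hence $\int\zeta|\nabla J|^2/f\ll\delta\log(1/\eps)$. The part of our region where $\zeta\neq1$ is relatively compact in $\cE^{\reg}$, so its contribution is bounded independently of $\eps$. As $\delta$ is arbitrarily small, (c) follows.
\end{proof}

\begin{notations}\label{not3}
Let $u$ be the characteristic function of a measurable union of leaves of $\cS^{\reg}$, extended to $\cE^{\reg}$ as a constant on the rays. Fix a smooth function $0\leq\chi\leq1$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,c_0)$. Put
$$
w(\xi,\mu):=\chi(|\mu|/\rho(\xi))\,|u(\xi\oplus\mu)-u(\xi)|^2 .
$$
Let $a(\xi,\eta)$ be the product of a Gaussian and a polynomial in $\eta\in V_x$, and let $\psi$ be a Lipschitz function on $\cE$ supported in $1/2\leq|\lambda|\leq2$. For $0<r<1$ define
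$$
a_r(\xi,\mu):=(2\pi)^{-b}\int a(\xi,r\eta)\,e^{iq(\eta,\mu)}\,d\eta,\qquad
\cQ_r(\psi,a):=-\frac12\iint\psi\,a_r\,w\;d\mu\,d\nu .
$$
This Fourier transform is flat, and the Hodge norm is its own dual with respect to $q$. So the kernel attached to $e^{-|\eta|^2}$ is $g_r=(4\pi r^2)^{-b/2}e^{-|\mu|^2/4r^2}$.
\end{notations}

The next lemma is an inequality of G\aa rding type, with an error small enough for our purpose.

\begin{lemma}\label{garding}
Let $\beta(\xi,\eta)$ be a homogeneous polynomial in $\eta$ of positive degree, with values in a Euclidean vector bundle on $\cE^{\reg}$. Assume that the coefficients of $\langle\beta(\xi,\eta),\beta(\xi,\eta')\rangle$ are bounded, with derivatives $O(1/\ell)$. Put $k:=(\beta e^{-|\eta|^2/2})_r$ and
$$
T_r^\beta(\xi):=\int k(\xi,\mu)\,\chi(|\mu|/\rho)\,\bigl(u(\xi\oplus\mu)-u(\xi)\bigr)\,d\mu .
$$
Then $\cQ_r(\psi,|\beta|^2e^{-|\eta|^2})=\int\psi\,|T_r^\beta|^2\,d\nu+o(r)$ as $r\to0$.
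\end{lemma}

\begin{proof}
Fix a small $c_1>0$. Changing a bounded integrand on the set $|\mu|>c_1\rho$ changes its integral against one of our kernels by $O(\min(1,r^2/\rho^2))$. The $\nu$-integral of this error is $o(r)$, by dominated convergence, because $\rho^{-1}$ is integrable. We make such changes freely.

Put $v(\mu)=u(\xi\oplus\mu)$ for $|\mu|\leq c_1\rho$, and $v(\mu)=0$ otherwise. The kernel $k$ is real or purely imaginary, and $\int k\,d\mu=0$. So we may replace $|T_r^\beta|^2$ by
$$
\Bigl|\int kv\,d\mu\Bigr|^2=-\frac12\iint\langle k(\xi,\mu),k(\xi,\mu')\rangle\,|v(\mu)-v(\mu')|^2\,d\mu\,d\mu',
$$
and then restrict the integral to $|\mu|,|\mu'|\leq c_1\rho$. Integrate against $\psi\,d\nu$, and use the variables $\xi'=\xi\oplus\mu'$, $\mu'$, $\mu''=\mu-\mu'$. This substitution is injective, since $\xi=\xi'\oplus(-\mu')$. By Lemma \ref{est}, (b), we have $|v(\mu)-v(\mu')|^2=w(\xi',\mu'')$.

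Now replace $\xi$ by $\xi'$ in $\psi$, in the product of the kernels, and in the measure. By Lemma \ref{est}, (a) and (b), the error in the integrand is
$$
\ll\frac{|\mu'|}{\rho(\xi')}\,r^{-2b}\,e^{-c(|\mu'|^2+|\mu''|^2)/r^2}\,w(\xi',\mu'')
$$
for some $c>0$. So the total error is
$$
\ll r\int\rho(\xi')^{-1}\Bigl(r^{-b}\int e^{-c|\mu''|^2/r^2}w(\xi',\mu'')\,d\mu''\Bigr)d\nu(\xi').
$$
The expression in parentheses is bounded, and tends to $0$ almost everywhere by Lebesgue's differentiation theorem. Hence this error is $o(r)$. It remains to integrate in $\mu'$, which by Plancherel's formula gives
$$
\int\langle k(\xi',\mu'+\mu''),k(\xi',\mu')\rangle\,d\mu'=(|\beta|^2e^{-|\eta|^2})_r(\xi',\mu'').\qedhere
$$
\end{proof}

\begin{theorem}\label{thma}
Let $d\geq5$, and let $B'$ be a connected finite \'etale cover of $B$. Then the foliation of $\cS^{\reg}$ by Hodge loci of real classes is ergodic: every measurable union of leaves has zero or full measure.
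\end{theorem}

\begin{proof}
Keep Notations \ref{not3}. Let $\psi\geq0$ be a smooth function of $|\lambda|$, supported in $[1/2,2]$ and equal to $1$ near $1$. It is constant along the leaves, because $|\lambda|^2=-q(\lambda)$. The letter $F$ will denote negligible functions, which may change from line to line.

\smallskip
\emph{Step 1: integration by parts along the leaves.} In this step gradient, divergence and Laplacian $\Delta$ are taken along the leaves, with $\mu$ and $\eta$ flat. By Lemma \ref{est}, (b), the factor $|u(\xi\oplus\mu)-u(\xi)|^2$ is locally constant on the leaves. The gradient of $\chi(|\mu|/\rho)$ is $O(1/\ell)$, and it is supported where $|\mu|\gg\rho$. Moreover $|\nabla g_r|\ll r^{-b}e^{-|\mu|^2/8r^2}$. So the bounded vector field $\psi\int w\,\nabla g_r\,d\mu$ has divergence
$$
\psi\int w\,\Delta g_r\,d\mu+O\bigl(\ell^{-1}\min(1,r^2/\rho^2)\bigr).
$$
This divergence is $\nu$-integrable. Its integral vanishes, as one sees on multiplying the field by the cutoffs $1-\zeta$ of Notations \ref{not2}, (v). Since $\Delta$ commutes with the Fourier transform, Lemma \ref{est}, (c), gives
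\begin{equation}\label{stokes}
|\cQ_r(\psi,\Delta e^{-|\eta|^2})|\leq rF(r).
\end{equation}

\smallskip
\emph{Step 2: a differential inequality.} Let $v_1,\dots,v_m$ be a unitary basis of $K_\xi$, and write $\theta_i=\theta_{v_i}$. For a flat real class $\eta$ put
$$
s=\eta^{0,2},\qquad y=\eta^{1,1},\qquad X_i=\langle\theta_iy,s\rangle,\qquad A(\eta)=\sum_i|\theta_i\eta|^2 .
$$
The section $s$ of $\cH^{0,2}$ is holomorphic, with covariant derivative $-\theta y$. The curvature formula for $\cH^{0,2}$ gives $\partial_i\bar\partial_i|s|^2=|\theta_iy|^2+|\theta_i^*s|^2=|\theta_i\eta|^2$, and we have $\partial_i|s|^2=-X_i$. As the leaves are K\"ahler, (\ref{norm}) shows that $\Delta e^{-|\eta|^2}$ is a nonzero constant multiple of
$$
\Bigl(A-4\sum_i|X_i|^2\Bigr)e^{-|\eta|^2}.
$$
Consider the vectors $e_i=(\theta_iy,\overline{\theta_i^*s})$ and $e=(\sqrt2\,s,y)$ of $\cH^{0,2}\oplus\cH^{1,1}$. They satisfy $|e_i|=|\theta_i\eta|$ and $|e|=|\eta|$. Since $y$ is real, $\langle e_i,e\rangle=(1+\sqrt2)X_i$. By Lagrange's identity
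$$
4\sum_i|X_i|^2=\kappa\,(A|\eta|^2-W),\qquad W:=\sum_i|e_i\wedge e|^2,\qquad \kappa:=\frac{4}{(1+\sqrt2)^2}<1 .
$$
Let $P(r)$, $P_1(r)$, $P_2(r)$ be the values of $\cQ_r(\psi,\cdot)$ on $Ae^{-|\eta|^2}$, $A|\eta|^2e^{-|\eta|^2}$, $We^{-|\eta|^2}$. Then (\ref{stokes}) reads $|P-\kappa P_1+\kappa P_2|\leq rF$. Lemma \ref{garding} applies to $\beta=(e_i\wedge e)_i$, by Lemma \ref{est}, (a), and gives $P_2\geq-o(r)$. Differentiating the kernel in $r$ we get $rP'=2P-2P_1$. Therefore
$$
rP'(r)\leq-cP(r)+rF(r),\qquad c:=2/\kappa-2>0 .
$$
Since $P$ is bounded, $r^cP(r)\to0$ as $r\to0$. Integrating from $0$ we deduce
\begin{equation}\label{Pbound}
P(r)\leq r^{-c}\int_0^rs^cF(s)\,ds\leq rF^\sharp(r).
\end{equation}

\smallskip
\emph{Step 3: the perimeter vanishes.} For $\beta=\eta$, write $T_r^\beta=iY_r$, with $Y_r(\xi)\in V_x$. By Lemma \ref{garding} for $\beta=(\theta_i\eta)_i$, and by (\ref{Pbound}), we have $\int\psi A(Y_r)\,d\nu\leq rF(r)$.

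Let $\phi\geq0$ be a smooth function with compact support, contained in the set of nondegenerate points where $\psi=1$. On this support, for every $Y\in V_x$,
$$
|Y|^2\ll A(Y)+q(Y,\lambda)^2,
$$
where from now on the constants depend on $\phi$. We claim that $q(Y_r,\lambda)=O(r)$ there. Let $\tilde g$ be the product of $(e^{-|\eta|^2/2})_r$ and $\chi(|\mu|/\rho)$. Up to a constant factor and an error $O(r)$, the number $q(Y_r,\lambda)$ equals $r\int\partial_\lambda\tilde g\cdot u(\xi\oplus\mu)\,d\mu$, where $\partial_\lambda$ is the derivative in $\mu$ in the direction $\lambda$. As $u$ is constant on the rays, $\int\operatorname{div}_\mu(\tilde g\cdot(\lambda+\mu))\,u(\xi\oplus\mu)\,d\mu=0$. The claim follows, because $\operatorname{div}_\mu(\tilde g\,\mu)$ is bounded in $L^1$.

Thus $\int\phi|Y_r|^2d\nu\leq rF(r)$, and Lemma \ref{garding} gives $\cQ_r(\phi,|\eta|^2e^{-|\eta|^2})\leq rF(r)$. Put
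$$
E(r):=\iint\phi\,g_r\,w\;d\mu\,d\nu=-2\,\cQ_r(\phi,e^{-|\eta|^2}).
$$
Then $E(r)\to0$ as $r\to0$, and $rE'(r)=4\,\cQ_r(\phi,|\eta|^2e^{-|\eta|^2})$. So $E(r)/r$ is negligible, and there is a sequence $r_j\to0$ with $E(r_j)=o(r_j)$.

In a small foliation chart where $\phi>0$ write $u=U\circ D$, and let $U_r$ be the convolution of $U$ with a standard mollifier of radius $r$. Since $U$ only takes the values $0$ and $1$, we have $|U(\lambda+\mu)-U(\lambda)|=|U(\lambda+\mu)-U(\lambda)|^2$. It follows that $\int|\nabla U_r|\ll E(r)/r$ on compact subsets of the chart. Taking $r=r_j$ we see that the distributional gradient of $U$ is zero. Hence $u$ is almost everywhere constant near each nondegenerate point, and we conclude by Lemma \ref{nondeg}.
\end{proof}

\section{Proof of the announced results}

We now bring in the integral structure, and begin by listing the known results which we use.

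\begin{notations}\label{not4}
(i) For a nondegenerate even lattice $L$, let $\Gamma(L)$ be the group of isometries which lie in the identity component $SO(L_\bR)^\circ$ and act trivially on $L^*/L$. If $L$ contains an orthogonal sum of two hyperbolic planes, then $\Gamma(L)$ is transitive on the primitive vectors of $L^*$ with given square and given class in $L^*/L$ (Eichler's criterion, \cite{GHS}, \S3).

(ii) Suppose that $L$ is generated by a set of vectors of square $-2$, which is a single orbit under the group generated by the corresponding reflections. Suppose that this set contains a distinguished basis of vanishing cycles of the surface singularity $U_{12}$, whose principal part is $z_1^3+z_2^3+z_3^4$. Then $L$ contains an orthogonal sum of two hyperbolic planes, and the reflection group contains $\Gamma(L)$ (Ebeling \cite{Eb}; see \cite{Beau}).

(iii) Let $H=SO(L_\bR)^\circ$, where $L$ has signature $(r_+,r_-)$ with $r_\pm\geq5$. Let $\Gamma'$ have finite index in $\Gamma(L)$, and let $H_1\subset H$ be the stabilizer of a vector $y_0$ of square $-1$. It is a connected simple group of real rank $\geq2$, so it has property (T) \cite{BHV}. Let $O$ be a $\Gamma'$-orbit of vectors of square $-1$ with rational direction. Then $Z_O:=\{\Gamma'g:gy_0\in O\}$ is a closed $H_1$-orbit in $\Gamma'\backslash H$, with an invariant probability measure $m_O$. Along any sequence of distinct orbits, $m_O$ converges to the Haar probability measure (\cite{DM}, \cite{MS}; see \cite{EO}). By unfolding, the orbits $O$ then equidistribute on the quadric $q=-1$, with density proportional to the covolume of their stabilizers.

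(iv) Let $\mathcal L$ be a coset of a lattice in a nondegenerate rational quadratic space of dimension $n\geq5$, and let $\mathcal D$ be a box. As $R\to\infty$, uniformly in $t=O(R^2)$,
\begin{equation}\label{circle}
\#\{y\in\mathcal L\cap R\mathcal D:q(y)=t\}=\mathfrak S_{\mathcal L}(t)\,v_{\mathcal D}(t/R^2)\,R^{n-2}+o(R^{n-2}).
\end{equation}
Here $t$ ranges over a cyclic group containing $q(\mathcal L)$, and $v_{\mathcal D}(t)$ is the Leray volume of $\mathcal D\cap\{q=t\}$. The singular series $\mathfrak S_{\mathcal L}$ converges absolutely and uniformly, so it is a uniform limit of periodic functions of $t$. This is the classical outcome of the circle method (\cite{Birch}, \cite{HB}); the coset only affects the singular series. In particular the left hand side is $O(R^{n-2})$ for $R\geq1$.

(v) Fix a point of $B$. Let $V$ be the real primitive cohomology there, $P\subset V$ the primitive lattice, and $Q=\{q=-1\}\subset V$. Orthogonal projection identifies $H^2(X;\bZ)/\bZ h$ with $\Lambda:=P^*$. A primitive $\lambda\in\Lambda$ has type $\tau=(N,k)$ when its class in $\Lambda/P\cong\bZ/d$ is $k$ and $q(\lambda)=-R^2$, where $R:=\sqrt{N/d}$. Denote by $\oc_\tau$ the set of these vectors.

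Let $\Gamma$ be the monodromy group. By \cite{Beau} it contains $\Gamma(P)$, and $P$ contains two hyperbolic planes as in (i). For $M\geq1$ let $\Gamma_M$ be the kernel of the action of $\Gamma(P)$ on $\Lambda/M\Lambda$. It is normal of finite index in $\Gamma$.

(vi) Let $\widetilde B\to B$ be the Galois cover with group $\Gamma$, and let $\widetilde\cS\subset\widetilde B\times Q$ be the sphere bundle of real $(1,1)$-classes. A \emph{transversal} $(T,\sigma)$ is a nonempty relatively compact open set $T\subset Q$ with boundary of measure zero, together with a continuous section $\sigma:T\to\widetilde\cS^{\reg}$ of the projection to $Q$. Given two transversals and $\gamma\in\Gamma$, the set of $\lambda$ for which $\gamma\sigma(\lambda)$ and $\sigma'(\gamma\lambda)$ lie on the same leaf is open. We call the restriction of $\gamma$ to this set a \emph{holonomy}.

For $\lambda\in\oc_\tau\cap RT$, the point $\sigma(\lambda/R)$ defines a smooth point of $NL(\tau)$, which lies on a unique component. This component is general, and we call it \emph{the component of $\lambda$}. Holonomies preserve it, because the leaves are connected and consist of smooth points.
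\end{notations}

\begin{lemma}\label{base}
Let $C\subset\Ps^3$ be the smooth curve defined by the maximal minors of a general $s\times(s+1)$ matrix of linear forms, where $s=d-3$. Let $X$ be a smooth surface of degree $d$ containing $C$, and let $\lambda_0\in\Lambda$ be the class of $C$. Put $L_0:=P\cap\lambda_0^\perp$ and $\Gamma_0:=\Gamma(L_0)$. Then:

(a) the pair $(X,\lambda_0)$ is regular;

(b) $L_0$ contains an orthogonal sum of two hyperbolic planes, and the monodromy group of the family of smooth surfaces containing $C$ contains $\Gamma_0$.
\end{lemma}

\begin{proof}
We use the resolution $0\to\oc(-s-1)^{s}\to\oc(-s)^{s+1}\to\ic_C\to0$. Since $\ic_C(s)$ is globally generated, the general surface of degree $d$ through $C$ is smooth.

(a) This is the standard verification for general components (compare \cite{CHM}). Up to sign, $v\mapsto\theta_v\lambda_0$ is induced by the composition
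$$
H^0(\oc_X(d))\to H^0(\oc_C(d))\to H^1(N_{C/X})\to H^2(\oc_X).
$$
The first map is surjective because $H^1(\ic_C(d))=0$. The second is surjective because $H^1(N_{C/\Ps^3})\cong\operatorname{Ext}^2(\ic_C,\ic_C)=0$; this vanishing follows from the resolution, since $H^1(\ic_C(s+1))=H^2(\ic_C(s))=0$. The third is surjective because $H^2(\oc_X(C))$ is dual to $H^0(\ic_C(d-4))=0$.

(b) The surfaces through $C$ form a very ample linear system on the blowing-up of $\Ps^3$ along $C$, and the smooth ones are isomorphic to their strict transforms. The vanishing lattice of this system is $\{h,C\}^\perp=L_0$. By Lefschetz theory \cite{La}, the vanishing cycles generate $L_0$ and form one orbit, and their reflections generate the monodromy group. This group does not change when we restrict to the Zariski open set of surfaces which are smooth in $\Ps^3$.

By Notations \ref{not4}, (ii), it suffices to find a member with a $U_{12}$ point off $C$. Indeed a general pencil passing near it then morsifies this point. Take affine coordinates $z_1,z_2,z_3$ centred at a general point. Choose $g,g'\in H^0(\ic_C(s))$ with $g(0)\neq0$, $g'(0)=0$ and $\partial g'/\partial z_3(0)\neq0$. Then $g\,(z_1^3+z_2^3)+g'z_3^3$ has degree $d$. For the weights $(\frac13,\frac13,\frac14)$ its principal part is $z_1^3+z_2^3+z_3^4$, up to a scaling of the coordinates.
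\end{proof}

We take the surface $X$ of Lemma \ref{base} as base point. For $\lambda\in V$ let $\pi(\lambda)$ be its orthogonal projection to $\lambda_0^\perp$, so that $\pi(\Lambda)\subseteq L_0^*$. If $\lambda\in\Lambda$ and $\pi(\lambda)\neq0$, let $e(\lambda)$ be the largest integer dividing $\pi(\lambda)$ in $L_0^*$.

\begin{lemma}\label{count}
(a) For $N$ large, $\oc_\tau$ is a nonempty orbit of $\Gamma(P)$. There are numbers $n_\tau\gg R^{b-2}$ such that, as $N\to\infty$, for every $M$, every class $\mathfrak c$ in the image $\oc_\tau(M)$ of $\oc_\tau$ in $\Lambda/M\Lambda$, and every transversal,
$$
\#(\oc_\tau\cap\mathfrak c\cap RT)\sim n_\tau\vol(T)/\#\oc_\tau(M).
$$

(b) The number of $\lambda\in\Lambda\cap RT$ with $\pi(\lambda)\neq0$ and $e(\lambda)>e_0$ is $O(R^{b-2}/e_0)$, with a constant depending on $T$.
\end{lemma}

\begin{proof}
(a) Write $\Lambda$ as the orthogonal sum of two hyperbolic planes and a lattice $\Lambda'$. Choose $z\in\Lambda'$ of class $k$ and length $\leq R$, and coprime integers $x_1,x_2\in[R,2R]$. There are $\gg R^{b-2}$ choices. The congruence satisfied by $(N,k)$ says that $R^2+q(z)$ is an even integer. So we can solve $2(x_1y_1+x_2y_2)=-R^2-q(z)$ in integers $y_i=O(R)$. This gives $\gg R^{b-2}$ elements of $\oc_\tau$ of length $O(R)$.

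By Eichler's criterion $\oc_\tau$ is one orbit of $\Gamma(P)$. It splits into finitely many orbits of the normal subgroup $\Gamma_M$. These are permuted transitively, so their stabilizers have equal covolumes, and each class $\mathfrak c$ contains the same number of them. Now apply Notations \ref{not4}, (iii).

(b) There are $O(R)$ possible values of $q(\lambda,\lambda_0)$, and each of them determines $q(\pi(\lambda))$. For each value and each $e\ll R$, there are $O((R/e)^{b-3})$ possibilities for $\pi(\lambda)/e\in L_0^*$, by Notations \ref{not4}, (iv). Sum over $e>e_0$.
\end{proof}

An element of $\Gamma_0$ acts as a holonomy only on some neighbourhood of the ray of $\lambda_0$, depending on the element. The next lemma shows that finitely many elements suffice to connect most of each orbit. It is modelled on the fact that an expander graph keeps a giant component after a few vertices are removed.

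\begin{lemma}\label{giant}
For every $\eps>0$ there are a transversal $(T_0,\sigma_0)$ and subsets $\cG_\tau\subseteq\oc_\tau\cap RT_0$, of relative size $\geq1-\eps$ for $N$ large, with the following property: two elements of $\cG_\tau$ in the same $\Gamma_0$-orbit have the same component.
\end{lemma}

\begin{proof}
Use Notations \ref{not4}, (iii), for $L_0$ and $\Gamma_0$. Put $Z=\Gamma_0\backslash H$ and $Q_0=Q\cap\lambda_0^\perp=H/H_1$. Fix small balls $\Omega\subset Q_0$ and $\Omega_1\subset H_1$, and a smooth section $\varsigma:\Omega\to H$, such that $F_1:=\varsigma(\Omega)\Omega_1$ is relatively compact and injects into $Z$. Fix also a compact Kazhdan set $\Sigma\subset H_1$.

For $\delta>0$ choose a relatively compact set $F\subset H$ containing $F_1$, with boundary of measure zero, which injects into $Z$ with image of measure $>1-\delta$. We identify $F$ with its image. Put
$$
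K:=\overline Fy_0\subset Q_0,\qquad S:=\{\gamma\in\Gamma_0:\overline F\,\Sigma\cap\gamma\overline F\neq\emptyset\}.
$$
The set $K$ is compact and $S$ is finite. For an orbit $O\subset Q_0$ of rational directions, consider the finite graph with vertices $O\cap K$ and edges $\{y,\gamma y\}$, $\gamma\in S$. For all but finitely many $O$ we have $m_O(F)>1-2\delta$, and $m_O(F_1)$ is at least half the Haar measure of $F_1$. Fix such an $O$.

Let $Y$ be a union of connected components of the graph, and put $A_Y:=\{g\in F:gy_0\in Y\}\subseteq Z_O$. Suppose that $g\in A_Y$, $l\in\Sigma$, and $gl=\gamma g'$ with $\gamma\in\Gamma_0$, $g'\in F$. Then $\gamma\in S$ and $gy_0=\gamma g'y_0$, so $g'\in A_Y$. Hence $m_O(A_Yl\setminus A_Y)\leq2\delta$ for all $l\in\Sigma$. Property (T), applied to the characteristic function of $A_Y$ in $L^2(Z_O)$, gives
$$
m_O(A_Y)\,(1-m_O(A_Y))\ll\delta,
$$
with a constant independent of $O$ and $\delta$. So $m_O(A_Y)$ is always within $O(\delta)$ of $0$ or of $1$. Adding the components one at a time, we find a single component $Y_O$ with $m_O(A_{Y_O})\geq1-O(\delta)$. The points of $O\cap\Omega$ account for pieces of $Z_O\cap F_1$ of equal measure. Therefore $Y_O$ contains a proportion $1-O(\delta)$ of $O\cap\Omega$. We choose $\delta$ so that this proportion exceeds $1-\eps/2$.

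Let $\hat\lambda_0\in Q$ be the positive multiple of $\lambda_0$. By Lemma \ref{base}, (a), there is a section $\sigma_0$ near $\hat\lambda_0$ through $(X,\hat\lambda_0)$, and the smooth surfaces containing $C$ lie on one leaf. By Lemma \ref{base}, (b), each $\gamma\in\Gamma_0$ is then a holonomy from $\sigma_0$ to itself on a neighbourhood of $\hat\lambda_0$. Put $\lambda(t,y):=\sqrt{1-t^2}\,\hat\lambda_0+ty$, so that $\gamma\lambda(t,y)=\lambda(t,\gamma y)$. Choose $t_0>0$ so small that all $\gamma\in S$ are holonomies at $\lambda(t,y)$, for $0\leq t\leq2t_0$ and $y\in K$. Let $T_0:=\{\lambda(t,y):t_0<t<2t_0,\ y\in\Omega\}$.

Finally let $\cG_\tau$ be the set of vectors $R\lambda(t,y)\in\oc_\tau\cap RT_0$ such that the orbit $O$ of $y$ is not exceptional and $y\in Y_O$. The exceptional orbits give finitely many $y\in\Omega$, hence only $O(R)$ vectors. So $\cG_\tau$ has the required size, by Lemma \ref{count}, (a). Two of its elements in the same $\Gamma_0$-orbit are joined by a chain of holonomies.
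\end{proof}

\begin{theorem}\label{thmb}
For $N$ large there are components $\cC(\tau)$ of $NL^{\gen}(\tau)$ such that, for every transversal $(T,\sigma)$, the proportion of the elements of $\oc_\tau\cap RT$ whose component is $\cC(\tau)$ tends to $1$ as $N\to\infty$.
\end{theorem}

\begin{proof}
Let $\tau_j$ be a sequence of types with $N_j\to\infty$, and write $\oc_j$, $\cG_j$, $R_j$, $n_j$ for the corresponding objects. We pass to subsequences freely. In particular we assume that, for each $M$, the set $\oc_j(M)$ is eventually independent of $j$.

\smallskip
\emph{Step 1: densities are constant.} Let $\cC_j$ be any component of $NL^{\gen}(\tau_j)$. We claim that along a subsequence there is $\alpha\in[0,1]$ such that, for every transversal, every $M$ and every $\mathfrak c\in\oc_j(M)$, the proportion of $\oc_j\cap\mathfrak c\cap R_jT$ with component $\cC_j$ tends to $\alpha$.

Take a countable $\Gamma$-invariant family of transversals meeting all the leaves. On each of them, give mass $\#\oc_j(M)/n_j$ to the points $\lambda/R_j$, where $\lambda\in\oc_j\cap\mathfrak c$ has component $\cC_j$. By Lemma \ref{count}, (a), and a diagonal argument, these measures converge along a subsequence to $u_{\mathfrak c}\cdot\vol$, with $0\leq u_{\mathfrak c}\leq1$. The holonomies defined by elements of $\Gamma_M$ preserve the measures. Therefore the convergence extends to all transversals, and $u_{\mathfrak c}$ is invariant under these countably many holonomies. After a change on a null set, $u_{\mathfrak c}$ thus defines a function constant on the leaves of $\cS^{\reg}$ over $B'=\Gamma_M\backslash\widetilde B$. By Theorem \ref{thma} it is constant almost everywhere.

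The constant does not depend on $\mathfrak c$, because $\Gamma$ permutes the transversals and is transitive on $\oc_j(M)$. Averaging over $\mathfrak c$ shows that it equals the constant for $M=1$. This proves the claim. We call $\alpha$ the \emph{density} of the sequence $\cC_j$.

\smallskip
\emph{Step 2: there are sequences of density close to $1$.} Fix a small $\eps>0$, and take $T_0$ and $\cG_j$ from Lemma \ref{giant}. We may assume that the counting measures of $\cG_j/R_j$, divided by $n_j$, converge to $g\cdot\vol$. Then $g\leq1$, and the set $E=\{g\geq1-2\eps\}\subseteq T_0$ has positive measure.

Choose $\gamma_0\in\Gamma$ with $q(\lambda_0,\gamma_0\lambda_0)\neq\pm q(\lambda_0)$, and $M$ so large that the same holds for every element of $\Gamma_M\gamma_0$. Apply Theorem \ref{thma}, over $\Gamma_M\backslash\widetilde B$, to the leaves through $\sigma_0(E)$ and through $\gamma_0\sigma_0(E)$. We get a holonomy $\gamma\in\Gamma_M\gamma_0$ from $\sigma_0$ to itself, whose image $T'$ meets $E\cap\gamma E$ in a set of positive measure. Put $\lambda_1:=\gamma\lambda_0$. The plane $\Pi$ spanned by $\lambda_0$ and $\lambda_1$ is nondegenerate. As coordinates of $\lambda\in V$ we use
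$$
a=q(\lambda,\lambda_0),\qquad a'=q(\lambda,\lambda_1),\qquad y=\text{the projection of $\lambda$ to $\Pi^\perp$}.
$$

Take a density point of $T'\cap E\cap\gamma E$ where $y\neq0$. Near it, $a$, $a'$ and all but one of the coordinates of $y$ form a chart of $Q$. A small cube of this chart has the form
$$
T=\{\lambda\in Q:a\in I,\ a'\in I',\ y\in\mathcal D\}\subseteq T',
$$
with intervals $I,I'$ and a box $\mathcal D$. We take it so small that the mean values of $g$ and $g\circ\gamma^{-1}$ on $T$ exceed $1-3\eps$, and that the Leray volume of the fibre over $(a,a')$ varies by a factor at most $1+\eps$.

Call $\lambda\in\Lambda\cap R_jT$ \emph{good} if $\lambda$ and $\gamma^{-1}\lambda$ belong to $\cG_j$, and $e(\lambda),e(\gamma^{-1}\lambda)\leq e_0$. By Lemma \ref{count} we can fix $e_0$ so that the last condition excludes at most $\eps\,\#(\oc_j\cap R_jT)$ vectors. Let $\lambda_0^*,\lambda_1^*$ be the basis of $\Pi$ dual to $\lambda_0,\lambda_1$. Put
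$$
\Lambda_1:=M_1(\bZ\lambda_0^*\oplus\bZ\lambda_1^*)\oplus M_1(\Lambda\cap\Pi^\perp),
$$
where $M_1$ is so divisible that $\Lambda_1\subseteq e_0!\,P$, and that $\pi(\Lambda_1)$ and $\pi(\gamma^{-1}\Lambda_1)$ lie in $e_0!\,L_0$. We claim:

\smallskip
$(*)$ \emph{two good vectors, congruent modulo $\Lambda_1$, have the same component if they have the same $a$ or the same $a'$.}

\smallskip
\noindent Suppose that $\lambda$ and $\lambda'$ have the same $a$. Then $\pi(\lambda)$ and $\pi(\lambda')$ have the same square, and they are congruent modulo $e_0!\,L_0$. It follows that $e(\lambda)=e(\lambda')=:e$, and that the primitive vectors $\pi(\lambda)/e$ and $\pi(\lambda')/e$ are congruent modulo $L_0$. By Eichler's criterion $\lambda$ and $\lambda'$ lie in the same $\Gamma_0$-orbit, and Lemma \ref{giant} applies. If they have the same $a'$, apply this argument to $\gamma^{-1}\lambda$ and $\gamma^{-1}\lambda'$, and then use the holonomy $\gamma$. This proves $(*)$.

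It remains to see that most pairs $(a,a')$ occur. Let $\cA_j$ be the set of vectors of $R_jT$ congruent modulo $\Lambda_1$ to an element of $\oc_j$. An element of $\cA_j\setminus\oc_j$ is divisible in $\Lambda$ by a prime $>e_0$, so it is among the vectors excluded above. Hence, for $j$ large, at most $10\eps\,\#\cA_j$ elements of $\cA_j$ are not good.

Define a \emph{cell} to be a coset of $M_1(\Lambda\cap\Pi^\perp)$ contained in $\oc_j+\Lambda_1$, with $(a,a')\in R_j(I\times I')$. There are $O(R_j^2)$ cells. The number of elements of $\cA_j$ in a cell is given by (\ref{circle}) for $\Pi^\perp$, with $t=-R_j^2-q(a\lambda_0^*+a'\lambda_1^*)$. Only finitely many cosets $\mathcal L$ occur. For a multiple $M_2$ of $M_1$ put
$$
\Lambda_2:=M_2(\bZ\lambda_0^*\oplus\bZ\lambda_1^*)\oplus M_1(\Lambda\cap\Pi^\perp).
$$
The cells contained in one coset $\mathfrak c$ of $\Lambda_2$ have the same $\mathcal L$. If $M_2$ is divisible enough, their singular series differ by as little as we please, uniformly in $j$. Recall that the Leray volumes are nearly constant, and that $\#\cA_j\gg R_j^{b-2}$. So for a suitable $M_2$ and $j$ large there are numbers $w_{\mathfrak c}\geq0$, depending on $j$, with
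$$
\sum_{\mathfrak c}\ \sum_{\text{cells }\mathfrak z\subseteq\mathfrak c}\bigl|\#(\cA_j\cap\mathfrak z)-w_{\mathfrak c}\bigr|\leq3\eps\,\#\cA_j .
$$
Therefore there is a coset $\mathfrak c$ with $n:=\#(\cA_j\cap\mathfrak c)>0$, in which the inner sum and the number of elements which are not good add up to at most $13\eps n$. We may assume that $\mathfrak c$ does not depend on $j$.

The cells of $\mathfrak c$ form a rectangular array, with rows indexed by $a$ and columns by $a'$. A cell with no good element contributes at least $w_{\mathfrak c}$ to the quantity just bounded. So such cells form a proportion $O(\eps)$ of the array; here and below the constants are absolute. Hence there is a row in which a proportion $1-O(\eps)$ of the cells contain a good element. By $(*)$, all good elements in the columns through these cells have one and the same component $\cC_j$. Their number is $(1-O(\eps))n$. Since $\mathfrak c$ is a union of classes modulo some $M\Lambda$, Step 1 shows that a subsequence of $\cC_j$ has density $\geq1-O(\eps)$.

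\smallskip
\emph{Step 3: conclusion.} Fix a transversal $(T_*,\sigma_*)$, and let $\cC(\tau)$ be a component which occurs most often in $\oc_\tau\cap RT_*$. If the theorem failed for this choice, Step 1 would give a sequence $\cC(\tau_j)$ of density $\alpha<1$. By Step 2, along a subsequence there would be components of density $>\alpha$. They would occur more often than $\cC(\tau_j)$ in $\oc_j\cap R_jT_*$, which is impossible.
\end{proof}

The statements of the Introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\cC(\tau)$ as in Theorem \ref{thmb}. By a partition of unity we may assume that $\varphi$ is supported in a small ball $B_0\subset B$, which we lift to $\widetilde B$. For $\lambda\in Q$ let $Z_\lambda$ be the union of the $m$-dimensional components of the Hodge locus of $\lambda$ in $B_0$. Then
$$
\vol_\varphi(NL^{\gen}(\tau))=\sum_{\lambda\in\oc_\tau}\vol_\varphi(Z_{\lambda/R}).
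$$
The sets $Z_\lambda$ form a bounded subanalytic family, so their volumes are uniformly bounded \cite{YC}.

Let $K\subset\widetilde\cS$ be the compact set lying over the support of $\varphi$. The image in $Q$ of $K\setminus\widetilde\cS^{\reg}$ is compact, and has measure zero by Sard's theorem. Choose a continuous function $0\leq f\leq1$ on $Q$ with compact support, equal to $1$ near this image, with $\int f<\eps$. If we weight the sum by $f(\lambda/R)$ we get $O(\eps n_\tau)$, by Lemma \ref{count}, (a).

On the other hand the support of $(1-f(\lambda))\varphi(x)$ is a compact subset of $\widetilde\cS^{\reg}$. Cover it by finitely many foliation charts. In each of them the plaques belonging to $NL(\tau)$ are indexed by $\oc_\tau\cap RT$, for a transversal $T$. By Theorem \ref{thmb} only $o(n_\tau)$ of these plaques lie outside $\cC(\tau)$. As $\eps$ is arbitrary,
$$
\vol_\varphi(NL^{\gen}(\tau))-\vol_\varphi(\cC(\tau))=o(n_\tau).
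$$
Finally, by Lemma \ref{nondeg} there is a foliation chart on which $\varphi$ is bounded below by a positive constant. Applying Theorem \ref{thmb} to it, we obtain
\begin{equation}\label{lower}
\vol_\varphi(\cC(\tau))\gg n_\tau\gg N^{b/2-1},
\end{equation}
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Theorem \ref{thmb} to a transversal consisting of nondegenerate points. We see that, for $N$ large, a very general point $\xi=(X,\lambda)$ of $\cC(\tau)$ is nondegenerate. At such a point every algebraic class stays algebraic along $\cC(\tau)$, so its primitive part is killed by $\theta_v$ for all $v\in K_\xi$. This primitive part is therefore a multiple of $\lambda$. Since $\lambda$ is primitive in $\Lambda$, we get $NS(X)=\bZ h\oplus\bZ L$.

It follows that the image of $\cC(\tau)$ is contained in no larger component of the Noether-Lefschetz locus, and that $\cC(\tau)$ has degree at most $2$ over its image. The degree of the image is its volume with respect to $\omega^m$. So the bound on the degree follows from (\ref{lower}) for one fixed $\varphi\leq1$. The last assertion follows from (\ref{lower}) for a function $\varphi$ supported in the given open set.
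\end{proof}

\end{document}
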